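\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\I}{\operatorname{I}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\ms}[1]{{\mathsf #1}}
\newcommand{\un}[1]{{\mathbf 1}_{#1}}
\newcommand{\jb}{\bar\jmath}

\title[Large deviations for hard spheres]{Stationary states and large deviations of the heat current for hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ hard spheres in dimension $d\ge2$, at any density below close packing. They are enclosed by a repulsive wall which contains hot scatterers with an arbitrary temperature profile, and inside the container their motion is deterministic. We prove that there is a unique stationary state. For finitely many reservoirs, the heat currents satisfy a full large deviations principle with the Gallavotti--Cohen symmetry. The zeros of the rate functional form the whole segment joining the origin to the stationary current. Thus the affine stretches found by Lefevere, Mariani and Zambotti for renewal processes also occur in an interacting mechanical system. We compute the functional for small temperature differences.
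\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations from Statistical Physics}
An affine stretch in a rate functional indicates that the system realizes a fluctuation by dividing its time between two regimes. Lefevere, Mariani and Zambotti \cite{LMZ} identified such a mechanism for renewal processes. If the waiting times have a heavy tail, the process can run for a fraction $\alpha$ of the time and then stand still, at no exponential cost.

Their motivation was the transport of heat by collisions. In \cite{LMZ1,LMZ2} they approximate deterministic collisional dynamics by independent tracers, which are thermalized at every collision, as in \cite{LZ}. The energy current then becomes a cumulative process of a renewal process, and its rate functional has two affine pieces. The question behind these works is whether the same singularities are present when the particles interact through the laws of mechanics.

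We answer this question for a gas of hard spheres. Two difficulties arise which are absent for tracers. The noise acts only at the boundary, on one sphere at a time, so that no renewal structure is apparent. Moreover the hard sphere flow is discontinuous, and out of equilibrium even the existence of a stationary state has to be proved. Our arguments require neither a low density nor a small temperature difference.

\subsection{A motivating example}
Place $N$ hard spheres in the cube $D=[-L,L]^3$, and confine their centers by the potential $U(q)=K\sum_{k=1}^3(|q^k|-L)_+^4$, with $K>0$ as large as one wishes. The only restriction on $N$ is that the spheres fit in the interior of the cube without touching. A sphere whose center penetrates the wall $D^c$ may hit a scatterer and leave it with a thermal velocity. The left half of the wall has temperature $T_1$, and the right half has temperature $T_0<T_1$. Let $Q_t$ be the energy given to the gas by the left half up to time $t$, and set $f:=1/T_0-1/T_1$. The results below contain the following statement.

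\begin{theorem}\label{t:example}
There is $\jb>0$ such that, for Lebesgue-a.e.\ initial state, $Q_t/t\to\jb$ a.s.\ and $Q_t/t$ satisfies a large deviations principle with speed $t$ and a good convex rate functional $\I$. One has $\I(-j)=\I(j)+fj$ for all $j\in\R$, and
\[
\I=0\ \text{ on }[0,\jb],\qquad \I(j)=f|j|\ \text{ on }[-\jb,0],\qquad \I>0\ \text{ outside }[0,\jb].
\]
\end{theorem}

\subsection{The dynamics and its stationary state}
Fix $d\ge2$ and $N\ge1$. The spheres have unit mass and unit diameter. The potential $U\colon\R^d\to[0,+\infty[$ is convex, of class $C^2$, and $U(q)/|q|\to+\infty$ as $|q|\to+\infty$. The \emph{container} is $D:=\{U=0\}$ and the \emph{wall} is $D^c$. We assume that
\begin{equation}\label{e:fit}
\text{the interior of $D$ contains $N$ points at mutual distances larger than $1$.}
\end{equation}
A state is a point $x=(q_i,v_i)_{i\le N}\in\R^{2dN}$ with $|q_i-q_j|\ge1$ for $i\ne j$. Its energy is
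\[
H(x):=\sum_{i=1}^N\Big(\frac{|v_i|^2}2+U(q_i)\Big).
\]
We write $dx$ and $|\cdot|$ for Lebesgue measure on the set of states, and $\iota$ for the map which reverses all velocities.

The hard sphere flow $\Phi_t$ solves $\dot q_i=v_i$, $\dot v_i=-\nabla U(q_i)$ between collisions. When $y:=q_i-q_j$ has length $1$ and $w:=(v_j-v_i)\cdot y>0$, the velocities change to $v_i+wy$ and $v_j-wy$. We call $w$ the \emph{impulse}. It is classical, see \cite{MPPP}, that $\Phi_t$ is defined for all times on an invariant set $\mc X_0\subset\{H>0\}$ of full measure, on which collisions are binary and locally finite in time. The flow preserves $dx$ and $H$, and $\Phi_t\iota=\iota\Phi_{-t}$.

The wall is described by two measurable functions on $D^c$, both bounded away from $0$ and $+\infty$: the density of scatterers $\gamma$ and the inverse temperature $\beta$. We set $\gamma:=0$ on $D$. The process $(X_t)_{t\ge0}$ follows $\Phi_t$, except that sphere $i$ is \emph{scattered} at rate $\gamma(q_i)(1+|v_i|)$. Its velocity is then replaced by a new one, with density $M_{\beta(q_i)}$, where
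\[
M_\beta(u):=\frac{(1+|u|)\,e^{-\beta|u|^2/2}}{\int(1+|v|)\,e^{-\beta|v|^2/2}\,dv}.
\]
This is a reservoir in the sense of Bergmann and Lebowitz \cite{BL}. If $\beta$ is constant, the Gibbs measure is invariant.

Let $\mc X$ be the set of $x\in\mc X_0$ from which the process a.s.\ never leaves $\mc X_0$. This set is absorbing, it has full measure, and the process does not explode, see Section~\ref{s:rev}. All states are understood to lie in $\mc X$, and $\bbP_x$ is the law of the process started at $x$. A \emph{shell} is a set $\mc C=\{E_1\le H\le E_2\}$ with $0<E_1<E_2<+\infty$.

\begin{theorem}\label{t:ness}
For every temperature profile, $(X_t)$ has a unique invariant probability $\mu$ on $\mc X$. The law of $X_t$ converges to $\mu$ in total variation, from every $x\in\mc X$. The measure $\mu$ has a density, which is bounded away from $0$ on every shell, and $\mu(e^{\theta H})<+\infty$ for all $\theta<\inf\beta$.
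\end{theorem}

\subsection{The large deviations rate functional}
To define the currents, suppose that $D^c$ is partitioned into \emph{reservoirs} $\mc W_0,\dots,\mc W_m$ with nonempty interiors, $m\ge1$, and that $\beta=\beta_a$ on $\mc W_a$. Let $Q^a_t$ be the sum of the energy changes caused by scatterings in $\mc W_a$ up to time $t$. Since $\sum_{a=0}^mQ^a_t=H(X_t)-H(X_0)$, we retain the vector $Q_t:=(Q_t^1,\dots,Q_t^m)$. The vector of \emph{affinities} is $f:=(\beta_0-\beta_a)_{1\le a\le m}$. With the convention $\lambda_0:=0$, let
\[
\mc D:=\big\{\lambda\in\R^m\,:\:\lambda_a-\lambda_b<\beta_a\ \text{ for all }a\ne b\text{ in }\{0,\dots,m\}\big\}.
\]
This bounded open convex set contains $0$, and it is invariant under the map $\lambda\mapsto-f-\lambda$.

\begin{definition}
Given a shell $\mc C$, set
\begin{equation}\label{e:Z}
Z_t(x,\lambda):=\E_x\big(e^{\lambda\cdot Q_t};\,X_t\in\mc C\big),\qquad Z_t(\lambda):=\int_{\mc C}Z_t(x,\lambda)\,dx.
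\end{equation}
For $\lambda\in\mc D$ and $j\in\R^m$ define
\[
\Lambda(\lambda):=\lim_{t\to+\infty}\frac1t\log Z_t(\lambda),\qquad \I(j):=\sup_{\lambda\in\mc D}\{\lambda\cdot j-\Lambda(\lambda)\}.
\]
\end{definition}

\begin{prop}\label{p:Lambda}
There is $\jb\in\R^m$ such that $Q_t/t\to\jb$ a.s., from every $x\in\mc X$. Moreover:
\begin{enumerate}[\rm(1)]
\item The limit $\Lambda$ exists and does not depend on $\mc C$. It is finite, convex and nonnegative on $\mc D$, and it tends to $+\infty$ at $\partial\mc D$.
\item $\Lambda(\lambda)=\Lambda(-f-\lambda)$ for all $\lambda\in\mc D$.
\item $\Lambda(\lambda)=(\lambda\cdot\jb)_++o(|\lambda|)$ as $\lambda\to0$.
\item If $f\ne0$, then the entropy production $f\cdot\jb$ is strictly positive.
\end{enumerate}
\end{prop}

\subsection{The large deviations principle for the heat currents}
Our main result is the following.

\begin{theorem}\label{t:ld}
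The functional $\I$ is finite, convex and good. For Lebesgue-a.e.\ $x$, every closed set $F\subset\R^m$ and every open set $O\subset\R^m$,
\begin{equation}\label{e:upper}
\varlimsup_{t\to+\infty}\frac1t\log\bbP_x(Q_t/t\in F)\le-\inf_F\I,
\end{equation}
\begin{equation}\label{e:lower}
\varliminf_{t\to+\infty}\frac1t\log\bbP_x(Q_t/t\in O)\ge-\inf_O\I.
\end{equation}
The functional satisfies
\begin{equation}\label{e:GC}
\I(-j)=\I(j)+f\cdot j\quad\text{for all }j,\qquad \{\I=0\}=\{\alpha\jb\,:\:\alpha\in[0,1]\}.
\end{equation}
Finally, for $x\in\mc X$, $\alpha\in[0,1]$ and $\delta>0$ there is $c>0$ such that, for large $t$,
\begin{equation}\label{e:poly}
\bbP_x\big(|Q_t/t-\alpha\jb|<\delta\big)\ge c\,t^{-dN-1}.
\end{equation}
\end{theorem}

\subsubsection{Some comments on the results}
\begin{enumerate}
\item The first identity in \eqref{e:GC} is the fluctuation theorem of Gallavotti and Cohen \cite{GC,LS}. Here it holds for every value of the current.
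\item The wall may be arbitrarily steep, but we use that $U$ is finite. In a rigid container the space of configurations can be disconnected, and uniqueness cannot hold at all densities. We do not treat rigid walls, nor the chains of locally confined particles considered in \cite{LMZ2}.
\item The number of spheres is arbitrary but fixed, and our constants depend on it. We make no claim about Fourier's law.
\end{enumerate}

\subsection{Relation with earlier approaches}
For renewal processes, the results of \cite{LMZ} have been extended to Markov renewal processes \cite{MZ} and to arbitrary rewards \cite{Zam}. For general Markov chains, subadditive arguments give weak large deviations principles, see \cite{Dau} for a recent account. These results do not supply the recurrence properties of a given mechanical system, which are the main issue here.

The closest earlier work on stationary states is that of Goldstein, Lebowitz and Presutti \cite{GLP} and of Goldstein, Kipnis and Ianiro \cite{GKI}. The latter authors treat Newtonian particles in a cavity with a nonconstant wall temperature, assuming a long-range repulsive potential. See \cite{BLR} for a discussion of the general problem. Stationary states are also known for billiards driven by thermostats \cite{KY} and for chains of oscillators \cite{EPR}. For such chains, a fluctuation theorem on an interval of values is proved in \cite{RT}. We are not aware of an earlier existence theorem, or large deviations principle, for colliding hard spheres driven out of equilibrium through the boundary.

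The heart of the paper is Proposition~\ref{p:reg}. It states that the gas regenerates with a probability which is bounded below uniformly on a shell, however close the initial state is to multiple collisions. The proof takes the gas apart one sphere at a time. Each extracted sphere is sent at high speed to graze the remaining ones, and the momentum which it leaves behind drives a further sphere into the wall. Fast particles were used to control a different model, made of tracers and rotating discs, in \cite{EJ}. Our estimate of the waiting times uses the convexity of the moment of inertia, as in \cite{Vas}. The passage from regeneration to large deviations follows the approach of Ney and Nummelin \cite{NN}.

\subsection{Affine stretches}
Near equilibrium, the shape of $\I$ can be computed. Fix $\beta_0$, and write $\I_f$ and $\jb_f$ to display the dependence on the affinities.

\begin{theorem}\label{t:scaling}
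There is a symmetric positive definite matrix $\kappa$ such that, for all $f,j\in\R^m$, as $\eps\downarrow0$,
\[
\eps^{-1}\jb_{\eps f}\to\kappa f,\qquad \eps^{-2}\I_{\eps f}(\eps j)\to\inf_{0<\alpha\le1}\frac{\|j-\alpha\kappa f\|^2}{4\alpha},
\]
where $\|j\|^2:=j\cdot\kappa^{-1}j$. The last expression equals
\[
\begin{cases}
\frac12\big(\|j\|\,\|\kappa f\|-f\cdot j\big)&\text{if }\|j\|\le\|\kappa f\|,\\[2pt]
\frac14\|j-\kappa f\|^2&\text{otherwise.}
\end{cases}
\]
\end{theorem}

The parameter $\alpha$ has the same meaning as in \cite{LMZ}. The gas conducts heat, with Gaussian fluctuations, during a fraction $\alpha$ of the time. For the rest of the time it is almost at rest inside the container. When $m=1$ one finds two affine pieces between two parabolic ones, as \cite{LMZ1} found for tracers. With more reservoirs, the graph is a cone above a whole ellipsoid. The symmetry of $\kappa$ is Onsager's reciprocity, and $\kappa$ is given by the Green--Kubo formula \eqref{e:kappa}.

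\section{The renewal structure}
In this section $\beta$ is arbitrary. Let $S_1<S_2<\cdots$ be the scattering times, $S_0:=0$ and $Y_n:=X_{S_n}$. We denote by $z_n$ the position of the $n$-th scattered sphere, and we set $\Delta_n:=H(Y_n)-H(Y_{n-1})$. The kernel of the Markov chain $(Y_n)$ is $\ms P$. The ball of radius $R$ centered at the origin is $B_R$. Positive constants $c,C$ may change from line to line.

\subsection{Waiting times}
\begin{lemma}\label{l:wait}
One has $\E_x(S_1)\to0$ as $H(x)\to+\infty$, and
\begin{equation}\label{e:wait}
\bbP_x(S_1>t)\le C\exp\Big(-c\,t\,\big(1\wedge\sqrt{H(x)}\big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Along the deterministic trajectory $\Phi_sx$, set
\[
\ell_t(x):=\int_0^t\sum_i(1+|v_i|)\,\un{(q_i\notin D)}\,ds,\qquad G:=\frac12\sum_i|q_i|^2.
\]
Then $\bbP_x(S_1>t)\le e^{-c\ell_t(x)}$. At a collision, $\dot G=\sum_iq_i\cdot v_i$ increases by the impulse. Hence, in the sense of distributions,
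\begin{equation}\label{e:virial}
\ddot G\ge2H-\sum_i\big(2U(q_i)+q_i\cdot\nabla U(q_i)\big).
\end{equation}

We first show that, for each $t>0$, the set $\{\ell_t\le1\}$ has bounded energy. Suppose that $\ell_t(x)\le1$. During $[0,t]$, each sphere either stays within distance $1$ of $D$, or stays outside $D$ and moves by at most $1$.

Assume that $|q_1(0)|$ is large. Join two spheres if their initial distance is at most $3$, and let $J$ be the connected component of sphere $1$. The spheres of $J$ move by at most $1$ and do not collide with the other ones. Their positions $q$ satisfy $|q-q_1(0)|\le3N+1$. By convexity,
\[
\nabla U(q)\cdot q_1(0)\ge U(q)-U(q-q_1(0))\ge U(q)-C.
\]
So the acceleration of the center of mass of $J$ in the direction $-q_1(0)$ has a lower bound which diverges with $|q_1(0)|$. Since this center of mass moves by at most $1$ in time $t$, the norm $|q_1(0)|$ is bounded. The same applies to every sphere. Thus $G$ is bounded on $[0,t]$, and \eqref{e:virial} gives $\ddot G\ge2H-C$. Hence $H$ is bounded, as claimed.

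By conservation of energy, if $H(x)$ is large enough then $\ell_{kt}(x)\ge k$ for all integers $k$. This proves the first assertion, and also \eqref{e:wait} for $H(x)\ge E_0$, with $E_0$ a constant.

On $\{H\le E_0\}$ the positions are bounded. Since $U$ is nonnegative and $C^2$, one has $|\nabla U|\le C\sqrt U$ on bounded sets. Therefore the sum in \eqref{e:virial} is at most $C\sqrt H\sum_i\un{(q_i\notin D)}$. Also $|\dot G|\le C\sqrt H$. Integrating \eqref{e:virial} gives $2Ht\le C\sqrt H(1+\ell_t)$, and \eqref{e:wait} follows.
\end{proof}

\subsection{Time reversal}\label{s:rev}
Consider the scattering of a sphere at the point $z$, from velocity $v$ to velocity $u$. The ratio between the rate of the opposite transition and the rate of this one is
\begin{equation}\label{e:db}
\frac{(1+|u|)M_{\beta(z)}(v)}{(1+|v|)M_{\beta(z)}(u)}=e^{\beta(z)(|u|^2-|v|^2)/2}.
\end{equation}
Since scatterings and the flow map absolutely continuous measures to absolutely continuous ones, $\mc X$ has full measure. The energies of the new velocities are dominated by an integrable i.i.d.\ sequence. Hence $H(Y_n)=O(n)$, the total rate after $n$ scatterings is $O(\sqrt n)$, and $S_n\to+\infty$ a.s.

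Let $\Theta X:=(\iota X_{t-s})_{0\le s\le t}$, made right-continuous. The flow is reversible and preserves $dx$, and the rates are even in the velocities. Applying \eqref{e:db} at each scattering, we get for every nonnegative functional $\Psi$ of the path on $[0,t]$
\begin{equation}\label{e:rev}
\int\E_x\big(\Psi(\Theta X)\big)\,dx=\int\E_x\big(\Psi(X)\,e^{\Sigma_t}\big)\,dx,\qquad\Sigma_t:=\sum_{n\ge1\,:\,S_n\le t}\beta(z_n)\Delta_n.
\end{equation}

\subsection{Regeneration}
Let $\mc A_{t,k}$ be the event that at most $k$ scatterings occur in $[0,t]$ and that $H\le k$ throughout this interval. On this event $\sum_{n:S_n\le t}|\Delta_n|\le k^2$.

\begin{prop}\label{p:reg}
For every shell $\mc C$ there are $T,k,c_0>0$ such that
\[
\bbP_x\big(X_T\in B,\ \mc A_{T,k}\big)\ge c_0|B|\qquad\text{for all $x\in\mc C$ and all Borel sets $B\subset\mc C$.}
\]
\end{prop}

Choose $R\ge10$ such that $B_{R-4}$ contains $D$ and the positions of all the states in $\mc C$. Choose points $p_1,\dots,p_N$ outside $B_{6R}$, at mutual distances at least $10$, and set
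\[
\mc O:=\{x\,:\:|q_i-p_i|<1,\ |v_i|<3\ \text{ for all }i\}.
\]
We first bring the gas into $\mc O$, and then produce a density there.

The following observation is used throughout. At bounded energy, the total scattering rate is bounded above, the rate of each sphere in the wall is bounded below, and the density of the new velocity is bounded below on bounded sets. So the probability of no scattering during a bounded time is bounded below. The same holds for the event that a given sphere, which stays in the wall during a time window of given length, is the first to be scattered, within that window, and receives a velocity in a given ball.

\begin{lemma}\label{l:extract}
There are $T_0,k,c>0$ such that, from every $x\in\mc C$, with probability at least $c$ the process enters $\mc O$ at a time $\sigma\le T_0$ and $\mc A_{\sigma,k}$ occurs.
\end{lemma}

\begin{proof}
We prescribe a bounded number of scatterings and forbid all others. The motion takes place in a fixed compact set, on which $\nabla U$ is bounded. Fix a small $\eps>0$ and set $\eta:=\eps^3$. The constants in $O(\cdot)$ depend only on $R$, $N$, $U$ and the points $p_i$.

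\smallskip\noindent\emph{Step 1: shots.}
Suppose that at time $0$ the energy is at most $E$ and sphere $j$ is at $z'$. Let $z$ be a target, with $z$ and $z'$ at distance at least $1$ from $D$. A \emph{shot} of $j$ to $z$, with parameter $V$, consists of two scatterings of $j$:
\begin{itemize}
\item the \emph{launch}, at a time $s\le1/V$, gives it a velocity within $\eta V$ of $V(z-z')$;
\item the second one, in the window $[s+1/V,\,s+(1+\eta)/V]$, gives it a speed at most $1$.
\end{itemize}
We always take $V$ very large in terms of $E$ and $\eps$. We write $O_E(1)$ for quantities bounded in terms of $E$ and $\eps$, uniformly in $V$. Until $j$ collides after the launch, the other spheres have speeds $O_E(1)$ and move by at most $\eta$, while $j$ stays within $O(\eta)$ of the segment $[z',z]$. If $j$ is in the wall during the second window, the shot has probability at least $c(E,V,\eps)>0$. We use three kinds of shots.

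\smallskip\noindent(a) \emph{Clear shot.} The segment $[z',z]$ is at distance at least $2$ from the other centers. No collision with $j$ occurs, and $j$ ends within $O(\eta)$ of $z$.

\smallskip
In (b) and (c), $J$ is a nonempty set of spheres in $B_{R-2}$. All spheres other than $j$ and those of $J$ lie outside $B_{5R}$. Let $l$ maximize $|q_l|$ over $J$, and let $e$ be a unit vector with $q_l=|q_l|e$. From $|q_i|\le|q_l|$ and $|q_i-q_l|\ge1$ we get
\begin{equation}\label{e:extreme}
e\cdot(q_l-q_i)\ge\frac1{2R},\qquad i\in J\setminus\{l\}.
\end{equation}

\noindent(b) \emph{Extraction.} Here $j=l$, $|q_l|\ge R-3$ and $z=3Re$. Let $W$ be the launch speed, which is of order $V$. By \eqref{e:extreme}, during the flight
\[
(q_l-q_i)\cdot(v_l-v_i)\ge W\Big(\frac1{2R}-O(\eta)\Big)-O_E(1)>0,\qquad i\in J\setminus\{l\}.
\]
So $l$ does not collide, even if it starts in contact with other spheres, and it ends within $O(\eta)$ of $z$.

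\smallskip\noindent(c) \emph{Grazing shot.} Here $j\notin J$. Take a unit vector $e'\perp e$ and set
\[
z_\pm:=q_l+\sqrt{1-\eps^2}\,e\pm3Re'.
\]
Sphere $j$ starts within $O(\eta)$ of $z_-$ and is shot to $z_+$. Let $v^*$ be its launch velocity, and $W:=|v^*|$. We claim that $j$ ends within $O(\eps)$ of $z_+$, that the spheres of $J$ move by $O(\eps)$, and that $J$ acquires a total momentum of size at least $\eps W/4$.

Set $y:=q_j-q_l$. Until the first collision of $j$ one has $y=\sqrt{1-\eps^2}\,e+se'+O(\eta)$, with $s$ increasing from $-3R$. By \eqref{e:extreme}, this collision is with $l$. It takes place at $s=-\eps(1+O(\eps))$. At that moment $-v^*\cdot y$ and the impulse $w_1$ both equal $\eps W(1+O(\eps))$.

Any number of further collisions may follow. To control them, consider
\[
\mc R:=|v_j-v^*|^2+\sum_{i\in J}|v_i|^2.
\]
Before the first collision of $j$ one has $\mc R=O_E(1)$. Consider the flight up to and including the first time at which $\sqrt{\mc R}>10\eps W$, if there is such a time. The flight lasts $O(1/W)$. So in this interval the spheres of $J$ move by $O(\eps)$, and $j$ stays within $O(\eps)$ of its straight path. By \eqref{e:extreme}, sphere $j$ can touch only $l$, and $e\cdot y\ge1/2$ at each contact. Moreover $v^*\cdot y$ is increasing, so that $-v^*\cdot y\le2\eps W$ at each contact.

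Collisions within $J$ preserve $\mc R$. A collision between $j$ and $l$ with impulse $w$ changes $\mc R$ by $-2w\,v^*\cdot y\le4\eps Ww$, and it increases $e\cdot v_j$ by at least $w/2$. Hence the sum of these impulses is at most $2\sqrt{\mc R}+1$. The external force changes $\mc R$ by $O(1)$. Altogether,
\[
\mc R\le O_E(1)+4\eps W\big(2\sqrt{\mc R}+1\big).
\]
For large $W$ this gives $\sqrt{\mc R}\le9\eps W$. So the threshold $10\eps W$ is never exceeded, and the above description holds during the whole flight. Every impulse pushes $J$ in a direction having positive scalar product with $-e$. Its momentum along $-e$ is thus at least $w_1/2-O_E(1)\ge\eps W/4$, which proves the claim.

\smallskip\noindent\emph{Step 2: iteration.}
By \eqref{e:wait}, with probability at least $1/2$ the first scattering occurs before a time $T_0-1$ depending only on $\mc C$. We prescribe a very large new velocity for it. Now the set $J$ of all spheres lies in $B_{R-4}$ and has a large total momentum. While $J$ is nonempty, we perform the following round.
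\begin{enumerate}[(i)]
\item Wait until $\max_{i\in J}|q_i|\ge R-3$. If the momentum of $J$ has size $P$, the motion of its center of mass shows that this takes a time $O(1/P)$.
\item Extract the outermost sphere of $J$ by (b). Call it $j$, and remove it from $J$.
\item If $J$ is still nonempty, bring $j$ to $z_-$ by clear shots and perform (c). This gives $J$ a large momentum for the next round.
\item Bring $j$ to $p_j$ by clear shots. During these, the momentum of $J$ changes only through the external force.
\end{enumerate}
The clear shots follow polygonal paths in the set
\[
\{z\,:\:|z|>R+2,\ |z-p_i|>4\text{ for }i\ne j\}.
\]
This set is open and connected because $d\ge2$. Its points with $2R\le|z|\le4R$, together with $p_j$, form a compact subset, so the paths can be chosen bounded and with a bounded number of segments. Hence the total number of shots is bounded independently of $x$.

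We fix the size of the first velocity, and then the parameters $V$ of the successive shots, each one large in terms of the energy bound reached so far. The whole procedure then lasts a time as small as we wish, and in particular less than $1$. Outside the waiting periods (i), the spheres of $J$ move by $O(\eps)$ in total, so they remain in $B_{R-2}$. A sphere brought to $p_j$ stays within distance $1$ of it, with speed less than $3$. After $N$ rounds the state is in $\mc O$. Each prescription has a conditional probability which is bounded below uniformly in $x$, and the lemma follows.
\end{proof}

\begin{lemma}\label{l:density}
There are $\delta\in\,]0,1/2]$ and $k,c>0$ such that $\bbP_x(X_t\in B,\ \mc A_{t,k})\ge c|B|$ for all $x\in\mc O$, $t\in[\delta,2\delta]$ and $B\subset\mc O$.
\end{lemma}

\begin{proof}
As long as $|q_i-p_i|<2$ for all $i$, the spheres stay in the wall and do not collide. So it is enough to consider one sphere. Let it be scattered exactly twice, at times $s_1\in[0,t/3]$ and $s_2\in[2t/3,t]$, with new velocities $u_1$ and $u_2$. For fixed $s_1,s_2$, its position and velocity at time $t$ form a Lipschitz function of $(u_1,u_2)$ on bounded sets, with a uniform constant.

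Every target $(q,v)$ with $|q-p_i|<1$ and $|v|<3$ is attained, with $|u_1|\le C/\delta$, $|u_2|\le4$, and a trajectory within distance less than $2$ of $p_i$. Indeed, flowing backwards from the target determines $u_2$ and the position at time $s_2$. For small $\delta$, the contraction principle solves the two-point problem for $\ddot q=-\nabla U(q)$ on $[s_1,s_2]$, with a solution $O(\delta^2)$-close to the segment.

Thus a set of targets of measure $b$ is attained from a set of such pairs $(u_1,u_2)$ of measure at least $cb$. The joint density of $(s_1,u_1,s_2,u_2)$ is bounded below there, and we conclude by integrating over $s_1,s_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:reg}]
Let $T_1:=T_0+1$. Apply Lemma~\ref{l:extract}, divide $[\sigma,T_1]$ into intervals with lengths in $[\delta,2\delta]$, and apply Lemma~\ref{l:density} on each of them. For some $k$ we obtain
\[
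\bbP_x(X_{T_1}\in B,\ \mc A_{T_1,k})\ge c|B|,\qquad x\in\mc C,\ B\subset\mc O.
\]
The sets $\mc C$ and $\mc O$ are invariant under $\iota$, and $\Sigma_{T_1}$ is bounded on $\mc A_{T_1,k}$. Hence, by \eqref{e:rev}, for $B\subset\mc C$
\[
\int_{\mc O}\bbP_x(X_{T_1}\in B,\ \mc A_{T_1,k})\,dx\ge c\int_{\iota B}\bbP_x(X_{T_1}\in\mc O,\ \mc A_{T_1,k})\,dx\ge c|B|.
\]
The Markov property gives the result with $T=2T_1$.
\end{proof}

\subsection{The stationary state}
Let $\omega\colon D^c\to\R$ be measurable, with $\inf\omega>0$ and $\inf(\beta-\omega)>0$. For $s\ge0$ define the kernel
\[
\ms K_sg(x):=\E_x\big(e^{\omega(z_1)\Delta_1-sS_1}g(Y_1)\big).
\]

\begin{lemma}\label{l:K}
There is $C=C(\omega)$ such that for all $x$, $s\ge0$ and $E>0$
\[
\ms K_s1(x)\le C\min\big(1,\ 1/s,\ \E_x(S_1)\big),\qquad \ms K_0\un{\{H<E\}}(x)\le CE^{d/2}.
\]
\end{lemma}

\begin{proof}
Let $v$ and $u$ be the old and the new velocity of the scattered sphere. The function $M_{\beta(z_1)}(u)e^{\omega(z_1)|u|^2/2}$ is bounded by $Ce^{-c|u|^2}$. Since $H(Y_1)\ge|u|^2/2$, the second bound follows. We also get $\ms K_s1(x)\le C\,\E_x(e^{-sS_1-c|v|^2})\le C$. Finally,
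\[
\E_x\big(e^{-sS_1-c|v|^2}\big)=\int_0^\infty e^{-st}\,\bbP_x(S_1>t)\sum_i\gamma(q_i)(1+|v_i|)e^{-c|v_i|^2}\,dt,
\]
where the sum is evaluated at $\Phi_tx$ and is bounded by a constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ness}]
For $0<\theta<\inf\beta$, Lemma~\ref{l:K} with $\omega\equiv\theta$ and Lemma~\ref{l:wait} give
\begin{equation}\label{e:drift}
\ms Pe^{\theta H}\le\tfrac12e^{\theta H}+C.
\end{equation}
Moreover $\ms PH^{-3/4}\le C$, because $|u|^{-3/2}$ is locally integrable for $d\ge2$. Fix $\theta:=\frac14\inf\beta$ and set
\[
\mc V:=e^{\theta H}+H^{-3/4},\qquad \ms L:=\tfrac12(1+\ms P).
\]
Then $\ms L\mc V\le\frac34\mc V+C$, and the sublevel sets of $\mc V$ are contained in shells. By considering the first scattering after time $T$ in Proposition~\ref{p:reg}, we find for $x$ in a shell $\mc C$ and an integer $k$
\[
2^{k+1}\ms L^{k+1}(x,\cdot)\ge\sum_{n=1}^{k+1}\ms P^n(x,\cdot)\ge c_0\int_{\mc C}\ms P(x',\cdot)\,dx'.
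\]
These are the hypotheses of Harris' theorem \cite{HM,MT}, namely a geometric drift for $\mc V$ and a minorization of a power of $\ms L$ on each sublevel set. Therefore $\ms P$ has a unique invariant probability $\pi$, and
\begin{equation}\label{e:gap}
\ms L^n\to1\otimes\pi\quad\text{exponentially fast, in operator norm on }\mc B:=\{g\,:\:\sup|g|/\mc V<+\infty\}.
\end{equation}
By \eqref{e:drift}, $\pi(e^{\theta'H})<+\infty$ for all $\theta'<\inf\beta$. Also $\pi(H^{-3/4})<+\infty$. Thus $\bar\tau:=\E_\pi(S_1)$ is finite by \eqref{e:wait}, and
\begin{equation}\label{e:mu}
\mu(g):=\frac1{\bar\tau}\,\E_\pi\Big(\int_0^{S_1}g(X_s)\,ds\Big)
\end{equation}
defines a probability with the stated exponential moments. It is invariant. Indeed, shifting the interval of integration by $t$ adds $\E_\pi\int_{S_1}^{S_1+t}g(X_s)\,ds$ and removes $\E_\pi\int_0^tg(X_s)\,ds$, and these two terms are equal.

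By \eqref{e:gap}, bounded $\ms P$-invariant functions are constant. So a shift-invariant event which has full probability under $\bbP_\pi$ has full probability under every $\bbP_x$. In particular $(Y_n)$ a.s.\ visits a fixed shell $\mc C$ infinitely often. After each visit, with probability bounded below, no scattering occurs for a time $T$. Hence the chain $(X_{nT})_n$ also visits $\mc C$ infinitely often. By Proposition~\ref{p:reg} this chain is Harris recurrent and aperiodic, and it has the invariant probability $\mu$. Its law therefore converges to $\mu$ in total variation, from every point \cite[Chap.~13]{MT}. The distance to $\mu$ is nonincreasing in $t$, so the same holds for $X_t$, and uniqueness follows.

Starting from an absolutely continuous law, we see that $\mu$ is absolutely continuous. Finally $\mu(B)\ge c_0\,\mu(\mc C)|B|$ for $B\subset\mc C$, and $\mu(\mc C)>0$ for every large enough shell.
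\end{proof}

\section{The functional $\I$}
From now on $\beta=\beta_a$ on $\mc W_a$. In this section we prove Proposition~\ref{p:Lambda}. Set
\[
\jb:=\E_\pi(Q_{S_1})/\bar\tau.
\]
The ergodic theorem gives $Q_{S_n}/n\to\bar\tau\jb$ and $S_n/n\to\bar\tau$, hence $Q_t/t\to\jb$. This holds a.s.\ under $\bbP_\pi$, and thus under every $\bbP_x$.

\subsection{Free energy}
By Proposition~\ref{p:reg}, for each $\lambda\in\R^m$ there is $c_\lambda>0$, locally bounded below in $\lambda$, such that
\[
Z_{t+T+t'}(\lambda)\ge c_\lambda Z_t(\lambda)Z_{t'}(\lambda).
\]
Also $Z_t(\lambda)$ is bounded below for bounded $t$, since there may be no scattering. By Fekete's lemma, $\Lambda(\lambda)$ exists in $]-\infty,+\infty]$ and
\begin{equation}\label{e:fekete}
c_\lambda Z_t(\lambda)\le e^{(t+T)\Lambda(\lambda)},\qquad t\ge0.
\end{equation}
Convexity follows from H\"older's inequality. If $\mc C\subset\mc C'$, we apply Proposition~\ref{p:reg} for $\mc C'$ at both ends of the time interval, and find that the two shells give the same limit.

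Since $\Sigma_t=\beta_0(H(X_t)-H(X_0))-f\cdot Q_t$, formula \eqref{e:rev} shows that the ratio $Z_t(\lambda)/Z_t(-f-\lambda)$ is bounded above and below, uniformly in $t$. This proves part (2) of Proposition~\ref{p:Lambda}.

We next relate $\Lambda$ to the kernels
\[
\ms P_{\lambda,s}\,g(x):=\E_x\big(e^{\lambda\cdot Q_{S_1}-sS_1}g(Y_1)\big),\qquad s\ge0.
\]
After a visit of $(Y_n)$ to $\mc C$, with probability bounded below there is no scattering up to the next integer time. Therefore, for $x\in\mc C$ and integers $k\ge1$,
\begin{equation}\label{e:compare}
\E_x\Big(\sum_{n\ge0}e^{\lambda\cdot Q_{S_n}}\un{(Y_n\in\mc C,\ k-1\le S_n<k)}\Big)\le CZ_k(x,\lambda).
\end{equation}
Conversely, the expected number of integers in $[S_n,S_{n+1}[$, given the past, is bounded on $\{Y_n\in\mc C\}$ by \eqref{e:wait}. So for $s\ge0$
\begin{equation}\label{e:series}
\sum_ke^{-sk}Z_k(\lambda)<+\infty\iff\sum_n\int_{\mc C}\ms P^n_{\lambda,s}\un{\mc C}\,dx<+\infty.
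\end{equation}

Let $\lambda\in\mc D$. By the definition of $\mc D$, there is $\theta'>0$ with $0<\lambda_a+\theta'<\beta_a$ for all $a=0,\dots,m$. Taking $\omega:=\lambda_a+\theta'$ on $\mc W_a$, we have
\begin{equation}\label{e:conj}
\ms P_{\lambda,s}\big(e^{\theta'H}g\big)=e^{\theta'H}\,\ms K_sg.
\end{equation}
By Lemma~\ref{l:K}, $\ms K_s1\le1/2$ for large $s$. Then the series in \eqref{e:series} converge, and $\Lambda(\lambda)<+\infty$.

\subsection{Slow states}
The next lemma provides the heavy tail which is responsible for the affine stretches.

\begin{lemma}\label{l:slow}
Let $\mc C:=\{1/2\le H\le3\}$. For large $L$,
\begin{equation}\label{e:slow}
\int_{\mc C}\bbP_x\Big(\sup_{t\le L}|Q_t|\le3\Big)\,dx\ge cL^{-dN-1}.
\end{equation}
Moreover $\Lambda\ge0$.
\end{lemma}

\begin{proof}
Let $q_1^0,\dots,q_N^0$ be points as in \eqref{e:fit}. For a small fixed $\eta>0$ consider
\[
\mc S:=\big\{x\,:\:|q_i-q_i^0|\le\eta,\ \ \eta/2\le L|v_i|\le\eta\ \text{ for all }i\big\}.
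\]
This set is invariant under $\iota$, and $|\mc S|=cL^{-dN}$. Starting from $\mc S$, the spheres move freely inside $D$ up to time $L$. By \eqref{e:wait} there is $A$ such that $S_1\in[L,AL]$ with probability at least $1/2$. If the new speed is in $[1,2]$, then $Y_1\in\mc C$.

Let $\mc E_k$ be the event that exactly one scattering occurs in $[0,k]$, and set $g_k(x):=\bbP_x(\mc E_k,\ X_k\in\mc C)$. We have just seen that $\sum_kg_k\ge c$ on $\mc S$. Here and below, $k$ and $k'$ range over the integers in $[L,AL+1]$. By \eqref{e:rev}, as measures on $\mc S$,
\[
\int_{\mc C}\bbP_{x'}(\mc E_k,\ X_k\in dx)\,dx'\ge c\,g_k(\iota x)\,dx.
\]
On the event on the left one has $\sup_{t\le k}|Q_t|\le3$. Integrating over $\mc S$ and summing over $k$, we get \eqref{e:slow}. By the Markov property at time $k$ we also obtain, with constants depending on $\lambda$,
\[
\sum_{k,k'}Z_{k+k'}(\lambda)\ge c\sum_{k,k'}\int_{\mc S}g_k(\iota x)\,g_{k'}(x)\,dx\ge cL^{-dN}.
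\]
Hence $Z_t(\lambda)$ does not decay exponentially.
\end{proof}

In particular $\Lambda(0)=0$, since $Z_t(0)\le|\mc C|$.

\subsection{Fast transfers}
Let $\mathbf e_1,\dots,\mathbf e_m$ be the canonical basis of $\R^m$, and $\mathbf e_0:=0$.

\begin{lemma}\label{l:burst}
For $a\ne b$ there are a shell $\mc C$, a time $t_0>0$, an open cone $\mc K\subset\R^d$ and $V_0>0$ with the following property. For every Borel function $g\ge0$ on $\R^m$,
\[
\int_{\mc C}\E_x\big(g(Q_{t_0});\,X_{t_0}\in\mc C\big)\,dx\ge c\int_{\mc K\cap\{|u|\ge V_0\}}e^{-\beta_a|u|^2/2}\inf_{|\zeta|\le C}g\Big(\frac{|u|^2}2(\mathbf e_a-\mathbf e_b)+\zeta\Big)\,du.
\]
\end{lemma}

\begin{proof}
Take two balls of radius $4\eta$, with centers $z$ and $z'$, contained in $\mc W_a$ and $\mc W_b$ respectively. Consider the initial states in which sphere $1$ is within $\eta$ of $z$, and the other spheres lie in small fixed balls, far from each other and from $[z,z']$. Let all speeds be in $[1,2]$. Choose $t_0$ so small that a sphere with initial speed at most $2$ moves by less than $\eta$ in time $t_0$. Let $\mc K$ be a narrow cone around $z'-z$.

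Suppose that sphere $1$ is the first to be scattered, before time $t_0/2$, with new velocity $u\in\mc K$, $|u|\ge V_0$. If $V_0$ is large, it crosses the ball of radius $3\eta$ around $z'$ before time $t_0$, along an almost straight line and without collisions. The scattering rate is proportional to $1+|v_i|$. So the total rate integrated over this flight is bounded above, and the rate of sphere $1$ integrated over the crossing is bounded below, uniformly in $u$. With conditional probability at least $c$, sphere $1$ is scattered during the crossing to a speed in $[1,2]$, and nothing else happens before $t_0$. In that case $X_{t_0}$ lies in a fixed shell and $Q_{t_0}=\frac12|u|^2(\mathbf e_a-\mathbf e_b)+O(1)$.
\end{proof}

With $g=e^{\lambda\cdot}$, the lemma shows that $Z_{t_0}(\lambda)\to+\infty$ when $\lambda_a-\lambda_b\uparrow\beta_a$. By \eqref{e:fekete}, $\Lambda\to+\infty$ at $\partial\mc D$. This completes the proof of part (1) of Proposition~\ref{p:Lambda}.

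\subsection{The singularity at the origin}\label{s:origin}
Recall that $\theta=\frac14\inf\beta$. Integrating over the new velocity as in Lemma~\ref{l:K}, and using \eqref{e:wait}, we get
\[
\E_x\Big(\big(1+S_1^{3/2}\big)\,e^{\theta|\Delta_1|/2}\,\mc V(Y_1)\Big)\le C\big(1+H(x)^{-3/4}\big)e^{\theta H(x)}\le C\mc V(x).
\]
Hence, for small $|\lambda|$ and $s\ge0$, the operator $\ms P_{\lambda,s}$ on $\mc B$ is a $C^1$ function of $(\lambda,s)$, and it is analytic in $\lambda$. The inverse temperatures enter only through $M_{\beta_a}$. So, for small changes of $f$, the operator is jointly $C^1$ in $(\lambda,s,f)$ and jointly analytic in $(\lambda,f)$.

By \eqref{e:gap} and perturbation theory \cite{Kato}, for $(\lambda,s)$ near $(0,0)$ the operator $\ms P_{\lambda,s}$ has a simple real eigenvalue $r=r(\lambda,s)$ near $1$, with the same regularity. Its spectral projection $\Pi_{\lambda,s}$ is close to $1\otimes\pi$, and for some fixed $\varrho<1$
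\[
\Big(\frac{1+\ms P_{\lambda,s}}2\Big)^n=\Big(\frac{1+r}2\Big)^n\Pi_{\lambda,s}+O(\varrho^n).
\]
At the origin,
\begin{equation}\label{e:dr}
r=1,\qquad\nabla_\lambda r=\bar\tau\jb,\qquad\partial_sr=-\bar\tau.
\end{equation}

Choose $\mc C$ with $\pi(\mc C)>0$. The identity of positive kernels
\[
\sum_n\ms P_{\lambda,s}^n=\frac12\sum_n\Big(\frac{1+\ms P_{\lambda,s}}2\Big)^n
\]
shows that the series in \eqref{e:series} converge if and only if $r(\lambda,s)<1$. Recall that $\Lambda\ge0$. Thus, for small $\lambda$, one has $\Lambda(\lambda)=0$ if $r(\lambda,0)\le1$, and otherwise $\Lambda(\lambda)$ is the root $s$ of $r(\lambda,s)=1$. By \eqref{e:dr},
\begin{equation}\label{e:kink}
\Lambda(\lambda)=\frac{\big(r(\lambda,0)-1\big)_+}{\bar\tau+o(1)},\qquad\lambda\to0.
\end{equation}
This remains true if $f$ varies and tends to a limit as $\lambda\to0$, with $\bar\tau$ evaluated at that limit. Part (3) of Proposition~\ref{p:Lambda} follows.

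\begin{lemma}\label{l:var}
If $e\in\R^m\setminus\{0\}$ and $e\cdot\jb=0$, then $\frac{d^2}{dt^2}r(te,0)\big|_{t=0}>0$.
\end{lemma}

\begin{proof}
Let $h\in\mc B$ be the derivative at $t=0$ of an eigenfunction of $\ms P_{te,0}$ which equals $1$ for $t=0$. Differentiating the eigenvalue equation once gives
\[
h(x)=\E_x\big(e\cdot Q_{S_1}+h(Y_1)\big).
\]
Hence $|h|\le Ce^{\theta H}$, and $h\in L^2(\pi)$. Differentiating twice and integrating against $\pi$ gives
\begin{equation}\label{e:var}
\frac{d^2}{dt^2}r(te,0)\Big|_{t=0}=\E_\pi\Big(\big(e\cdot Q_{S_1}+h(Y_1)-h(Y_0)\big)^2\Big).
\end{equation}
Suppose that this vanishes. Then $\bbP_\pi$-a.s., for all $0\le t<t'$,
\[
|e\cdot(Q_{t'}-Q_t)|\le Ce^{\theta H(X_t)}+Ce^{\theta H(X_{t'})}.
\]
By \eqref{e:mu}, the same holds $\bbP_\mu$-a.s. The density of $\mu$ is positive, so this contradicts Lemma~\ref{l:burst}, applied with $b=0$ and an index $a$ such that $e_a\ne0$.
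\end{proof}

We can now prove part (4). The function $\Lambda$ is convex and nonnegative, and $\Lambda(-f)=\Lambda(0)=0$. So it vanishes on the segment $[-f,0]$. By \eqref{e:kink}, $r(-tf,0)\le1$ for small $t>0$, whence $f\cdot\jb\ge0$. If $f\ne0$ and $f\cdot\jb=0$, Lemma~\ref{l:var} would give $r(-tf,0)>1$. The proof of Proposition~\ref{p:Lambda} is complete.

\smallskip
The properties of $\I$ stated in Theorem~\ref{t:ld} follow. It is convex and lower semicontinuous by definition. It is finite because $\mc D$ is bounded and $\Lambda\ge0$, and it is good because $\Lambda$ is finite near $0$. The change of variables $\lambda\mapsto-f-\lambda$ gives the first identity in \eqref{e:GC}. The zero set of $\I$ is the subdifferential of $\Lambda$ at $0$, which by part (3) is the segment $[0,\jb]$.

\section{Upper bound}
The end point in \eqref{e:Z} is confined to a shell. We show that removing this constraint does not change the exponential rate.

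\begin{lemma}\label{l:free}
Let $\lambda\in\mc D$. If the shell $\mc C$ is large enough, then for $x\in\mc C$ and $t>0$
\[
\E_x\big(e^{\lambda\cdot Q_t}\big)\le C\sum_{1\le k\le t+1}Z_k(x,\lambda).
\]
\end{lemma}

\begin{proof}
Let $\mc C=\{E_1\le H\le E_2\}$, take $\theta'$ and $\omega$ as in \eqref{e:conj}, and set $\ms Ng:=\ms K_0(\un{\mc C^c}g)$. By Lemma~\ref{l:K},
\[
\ms N1\le C,\qquad \ms N^21\le CE_1^{d/2}+C\sup_{H(x)>E_2}\E_x(S_1).
\]
By Lemma~\ref{l:wait}, $\ms N^21\le1/2$ if $E_1$ is small and $E_2$ is large. Then $\sum_l\ms N^l1\le C$. Since $\theta'>0$, formula \eqref{e:conj} gives for $y\in\mc C$
\[
\sum_{l\ge0}\E_y\big(e^{\lambda\cdot Q_{S_l}};\,Y_1,\dots,Y_l\notin\mc C\big)=e^{\theta'H(y)}\sum_{l\ge0}\ms N^le^{-\theta'H}(y)\le C.
\]
Now decompose $\E_x(e^{\lambda\cdot Q_t})$ according to the last index $n$ such that $S_n\le t$ and $Y_n\in\mc C$, and to the number $l$ of later scatterings before time $t$. The Markov property at $S_n$ yields
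\[
\E_x\big(e^{\lambda\cdot Q_t}\big)\le C\,\E_x\Big(\sum_{n\ge0}e^{\lambda\cdot Q_{S_n}}\un{(Y_n\in\mc C,\ S_n\le t)}\Big).
\]
We conclude by \eqref{e:compare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ld}, upper bound]
For $\lambda\in\mc D$ and $\delta>0$, the series $\sum_ke^{-k(\Lambda(\lambda)+\delta)}Z_k(x,\lambda)$ is integrable over $\mc C$. It is therefore finite for a.e.\ $x\in\mc C$. We let $\lambda$ and $\delta$ be rational and let $\mc C$ run through an exhausting sequence of shells. Since $\Lambda\ge0$, Lemma~\ref{l:free} shows that for a.e.\ $x$
\[
\varlimsup_{t\to+\infty}\frac1t\log\E_x\big(e^{\lambda\cdot Q_t}\big)\le\Lambda(\lambda),\qquad\lambda\in\mc D\cap\mathbb Q^m.
\]
As $\Lambda$ is continuous on $\mc D$, the supremum defining $\I$ can be restricted to rational $\lambda$. The exponential Chebyshev inequality then gives \eqref{e:upper} for compact sets, see \cite[Theorem 4.5.3]{DZ}. It also gives exponential tightness, because $0$ is an interior point of $\mc D$. So \eqref{e:upper} holds for all closed sets.
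\end{proof}

\section{Lower bound}
The G\"artner--Ellis theorem does not apply, since $\Lambda$ is not differentiable when $f\ne0$. We use regeneration to reduce the problem to Cram\'er's theorem.

We need an elementary fact. Let $\varphi_n$ be concave functions which converge pointwise to a finite function $\varphi$ on an open convex subset of $\R^m$. If the superlevel sets of $\varphi$ are compact, then
\begin{equation}\label{e:sup}
\sup\varphi_n\to\sup\varphi,
\end{equation}
even if $\varphi_n$ is defined on a larger convex set. Indeed, the convergence is locally uniform, and by concavity the maximum of $\varphi_n$ is eventually attained in a fixed superlevel set of $\varphi$.

\begin{proof}[Proof of Theorem~\ref{t:ld}, lower bound]
Fix $x\in\mc X$, $j\in\R^m$ and $\delta>0$. Take a shell $\mc C\ni x$, and let $T,k,c_0$ be as in Proposition~\ref{p:reg}. For $t>0$ consider the finite measure on $\R^m$
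\[
\nu_t(B):=c_0\int_{\mc C}\bbP_{x'}\big(Q_t\in B,\ X_t\in\mc C\big)\,dx'.
\]
Write a large time $u$ as $u=n(t+T)+u'$, with $0\le u'<t+T$. Alternate $n$ periods of length $T$, during which we impose the event of Proposition~\ref{p:reg}, with $n$ periods of length $t$ which end in $\mc C$. Forbid scatterings during the final time $u'$.

On this event, the joint law of the increments of $Q$ over the periods of length $t$ dominates $c\,\nu_t^{\otimes n}$, with $c>0$ independent of $n$. The other periods contribute at most $nk^2$ to $|Q_u|$. If $t$ is so large that $k^2+1<\delta(t+T)/2$, then for large $u$
\[
\bbP_x\big(|Q_u/u-j|<\delta\big)\ge c\,\nu_t^{*n}\big(\{\zeta\,:\:|\zeta/n-(t+T)j|<1\}\big).
\]
The Laplace transform of $\nu_t$ is $c_0Z_t(\lambda)$, which is finite near $0$ by \eqref{e:fekete}. Cram\'er's theorem \cite{DZ}, applied to the normalized measure, gives
\[
\varliminf_{u\to+\infty}\frac1u\log\bbP_x\big(|Q_u/u-j|<\delta\big)\ge-\sup_{\lambda\in\R^m}\Big\{\lambda\cdot j-\frac{\log(c_0Z_t(\lambda))}{t+T}\Big\}.
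\]
As $t\to+\infty$, the expression in braces converges on $\mc D$ to $\lambda\cdot j-\Lambda(\lambda)$, which tends to $-\infty$ at $\partial\mc D$. By \eqref{e:sup} the right hand side converges to $-\I(j)$. This proves \eqref{e:lower}, in fact for every $x\in\mc X$.

It remains to prove \eqref{e:poly}. Take a shell $\mc C$ which contains $x$ and the shell of Lemma~\ref{l:slow}, and set $t_1:=(\alpha t-T)_+$. By the law of large numbers and Theorem~\ref{t:ness}, with probability bounded below one has $X_{t_1}\in\mc C$ and $|Q_{t_1}-\alpha t\jb|<\delta t/2$. Apply Proposition~\ref{p:reg} on $[t_1,t_1+T]$, and then \eqref{e:slow} with $L=t$. With conditional probability at least $ct^{-dN-1}$, we get $|Q_t-Q_{t_1}|\le k^2+3$.
\end{proof}

Theorem~\ref{t:example} is the case $m=1$ of Theorem~\ref{t:ld} and Proposition~\ref{p:Lambda}. The formula on $[-\jb,0]$ follows from the two identities in \eqref{e:GC}.

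\section{Small temperature differences}
In this section we prove Theorem~\ref{t:scaling}. We write $\Lambda_f$ and $r_f$ for the quantities associated with the affinities $f$, and $\bar\tau$ now denotes the mean waiting time at $f=0$.

The function $\Lambda_0$ is even by Proposition~\ref{p:Lambda}-(2). So part (3) of the same proposition forces $\jb_0=0$. Define the symmetric matrix
\begin{equation}\label{e:kappa}
\kappa:=\frac1{2\bar\tau}\,\nabla_\lambda^2r_0(0,0).
\end{equation}
It is positive definite by Lemma~\ref{l:var}. By \eqref{e:var}, $2\kappa$ is the asymptotic covariance of the heat per unit time at equilibrium.

By Section~\ref{s:origin}, $r_f(\lambda,0)$ is analytic in $(\lambda,f)$ near the origin. It equals $1$ when $\lambda=0$, and its gradient in $\lambda$ vanishes at $(\lambda,f)=(0,0)$. Hence there is a matrix $\kappa'$ such that
\[
r_{\eps f}(\eps\lambda,0)-1=\eps^2\bar\tau\big(\lambda\cdot\kappa\lambda+\lambda\cdot\kappa'f\big)+O(\eps^3).
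\]
By \eqref{e:dr} and \eqref{e:kink},
\[
\eps^{-1}\jb_{\eps f}\to\kappa'f,\qquad\eps^{-2}\Lambda_{\eps f}(\eps\lambda)\to\big(\lambda\cdot\kappa\lambda+\lambda\cdot\kappa'f\big)_+.
\]
The last function is invariant under $\lambda\mapsto-f-\lambda$. For large $\lambda$ the positive part can be dropped, and comparing the linear terms gives $\kappa'f=\kappa f$.

The limit is superlinear in $\lambda$. So \eqref{e:sup} yields
\[
\eps^{-2}\I_{\eps f}(\eps j)\to\sup_{\lambda\in\R^m}\ \min_{0\le\alpha\le1}\big\{\lambda\cdot j-\alpha\,\lambda\cdot\kappa(\lambda+f)\big\}.
\]
The expression in braces is concave in $\lambda$ and affine in $\alpha$, and $\alpha$ ranges over a compact interval. We can therefore exchange the supremum and the minimum. For $\alpha>0$ the supremum over $\lambda$ equals
\[
\frac{\|j-\alpha\kappa f\|^2}{4\alpha}=\frac{\|j\|^2}{4\alpha}-\frac{f\cdot j}2+\frac{\alpha\|\kappa f\|^2}4,
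\]
and for $\alpha=0$ it equals the limit of this quantity as $\alpha\downarrow0$. If $f\ne0$, the optimal value is $\alpha=1\wedge(\|j\|/\|\kappa f\|)$, and if $f=0$ it is $\alpha=1$. This gives the two expressions in Theorem~\ref{t:scaling}. \qed

\end{document}
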